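\documentclass[12pt]{article}

\usepackage[T1]{fontenc} \usepackage[english]{babel}
\usepackage{latexsym, amssymb, amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eop}{\hfill$\Box$\bigskip}

\begin{document}

\title{Dense normal subgroups of groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
\noindent
Let $G$ be a closed group of automorphisms of a tree $T$ with no invariant proper subtree and no fixed end. M\"oller and Vonk proved that the closure $G^{++}$ of the group generated by the pointwise stabilizers of half-trees is trivial or topologically simple. We show that it is simple as an abstract group when it is non-trivial, compactly generated and $T$ is locally finite. In fact half-trees are not needed for this: every compactly generated, topologically simple, closed group of automorphisms of a locally finite tree is simple. Neither local finiteness nor compact generation can be omitted. One of the examples showing this is a compactly generated, topologically simple, totally disconnected locally compact group with a proper dense normal subgroup, which answers a question of Caprace, Reid and Willis.
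\end{abstract}

\section*{Introduction}

This paper is about the gap between topological and abstract simplicity for groups acting on trees. Throughout, {\em simple} means abstractly simple. A group $G$ of automorphisms of a tree $T$ is {\em geometrically dense} if it has no invariant proper non-empty subtree and no fixed end, and it has {\em property H} if every half-tree is fixed pointwise by some non-trivial element. Write $G^*$ for the subgroup generated by the pointwise stabilizers of half-trees and $G^{++}$ for the closure of $G^*$. M\"oller and Vonk \cite[Theorem~6]{MV} prove that if $G$ is closed, geometrically dense and has property H, then every non-trivial {\em closed} subgroup normalized by $G^{++}$ contains $G^{++}$, so that $G^{++}$ is {\em topologically} simple. The theorem of Tits \cite{Tits} on which this is modelled, and its extension by Banks, Elder and Willis \cite{BEW}, assume independence properties and produce simple groups. One would like to know whether $G^{++}$ is simple too.

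A small change in the proof of M\"oller and Vonk shows that $G^*$ is always simple (Theorem~\ref{TStar}), so the question is whether $G^*$ is closed. The positive part of the answer occupies the first half of the paper. It comes from the following theorem, in which $G^{(\infty)}$ is the intersection of the open subgroups of finite index in $G$, and in which nothing is assumed about half-trees.

\medskip

{\bf Theorem~\ref{TMain}}\ \
{\em Let $T$ be a locally finite tree and $G$ a closed subgroup of $\aut T$.

(i) Every normal subgroup of $G$, closed or not, that has finitely many orbits on the vertices of $T$ contains $G^{(\infty)}$.

(ii) If $G$ is compactly generated and topologically simple then $G$ is simple.}

\medskip

\noindent
Thus the words ``closed subgroup'' and ``topologically simple'' in the conclusion of M\"oller and Vonk can be replaced by ``subgroup'' and ``simple'' whenever $T$ is locally finite and $G^{++}$ is compactly generated. The topologically simple groups that Burger and Mozes \cite{BM} obtain from doubly transitive actions on the ends of a tree are also all simple.

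The closest earlier results are due to Caprace, Reid and Willis. They concern the class $\mathcal S$ of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. It is shown in \cite{CRW2} that $G\in\mathcal S$ is simple if it is locally decomposable (some open subgroup is a direct product of two non-discrete closed subgroups), or if it has a topologically finitely generated compact open subgroup $U$ with $\overline{[U,U]}$ open. Property H gives only what is there called weak decomposability, and that case is left open in \cite[Table~1]{CRW2}. Simplicity is also known for particular families, such as complete Kac--Moody groups \cite{Marquis} and the groups classified by Radu \cite{Radu}.

In the second half of the paper we show that both conditions are needed. Without compact generation of $G^{++}$ there is a counterexample in which $G$ is vertex transitive on the regular tree of degree 5 (Theorem~\ref{TFive}). Without local finiteness we have the following.

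\medskip

{\bf Theorem~\ref{TCounter}}\ \
{\em Let $p$ be an odd prime and $T$ the regular tree of countably infinite degree. There is a closed, geometrically dense, edge transitive subgroup $G$ of $\aut T$ with property H and compact edge stabilizers, such that $G$ is compactly generated, $G=G^{++}$ and $G/G^*\cong \Z_p/\Z$. In particular $G$ belongs to $\mathcal S$ and is not simple, nor even perfect.}

\medskip

\noindent
This answers \cite[Question~1]{CRW2}, which asks whether a group in $\mathcal S$ can have a proper dense normal subgroup. Examples that are not compactly generated were known before, see \cite[Section~3]{Willis} and \cite[Example~1.1]{CRW2}. Finally, in Appendix A the method behind Theorem~\ref{TMain} is used to show what remains true in general: every group in $\mathcal S$ has a smallest non-trivial normal subgroup, and that subgroup is simple.

\section{Background and terminology}

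\subsection{Graphs and the permutation topology}

The vertex set and edge set of a graph $X$ are written $VX$ and $EX$, and $B(x,r)$ is the set of vertices at distance at most $r$ from $x$. For $G\leq\aut X$ we write $G_x$ for the stabilizer of a vertex, $G_{(A)}$ for the pointwise stabilizer of a set $A$, and $G_x^{[r]}$ for $G_{(B(x,r))}$. The stabilizer $G_e$ of an edge is understood to fix both end-vertices.

The group $\aut X$ carries the {\em permutation topology}, in which the pointwise stabilizers of finite sets of vertices form a neighbourhood basis of the identity. A subgroup has the same orbits as its closure. Suppose $X$ is connected and locally finite. If $G$ is closed then the groups $G_x^{[r]}$ are compact and open. Conversely, a topological group that acts faithfully on $X$ with compact open vertex stabilizers is isomorphic, as a topological group, to its image in $\aut X$, and this image is closed.

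\subsection{Trees}

If $e=\{u,v\}$ is an edge in a tree $T$ then $T_{u,e}$ is the component of $T\setminus e$ containing $u$. When $T_{u,e}$ and $T_{v,e}$ are both infinite they are called {\em half-trees}. Whenever property H is mentioned the tree is assumed to be infinite. A geometrically dense group with property H cannot act on a line, so the following lemma applies to it.

\begin{lemm}\label{LDense}{\rm (\cite[Lemmes 4.1 and 4.4]{Tits}, \cite[Lemma~3]{MV})}
Let $T$ be an infinite tree that is not a line and let $G\leq \aut T$ be geometrically dense.

(i) Every non-trivial subgroup of $\aut T$ normalized by $G$ is geometrically dense.

(ii) Every edge of $T$ lies on the axis of a translation in $G$.
\end{lemm}

We use three facts from Bass--Serre theory \cite[I.5.2, I.5.4 and II.2.6]{Serre}. A group acting without inversion on a tree is the fundamental group of the quotient graph of groups. The vertex groups of a graph of groups embed in its fundamental group. The fundamental group of a finite graph of finite groups is virtually free, and hence residually finite.

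\section{The subgroup generated by stabilizers of half-trees}

\begin{theo}\label{TStar}
Let $T$ be any tree and let $G\leq\aut T$ be closed and geometrically dense, with property H. Then every non-trivial subgroup $N$ of $G$ normalized by $G^*$ contains $G^*$. Hence $G^*$ is simple, and $G^{++}$ is simple if and only if $G^*$ is closed.
\end{theo}

{\em Proof.} Two applications of Lemma~\ref{LDense}(i) show that $G^*$ and then $N$ are geometrically dense. Let $e=\{u,v\}$ be an edge and $g\in G_{(T_{u,e})}$. Choose a translation $h\in N$ whose axis contains $e$ and which translates in the direction from $u$ to $v$. For $i\geq 0$ the element $g_i=h^igh^{-i}$ fixes $h^i(T_{u,e})$ pointwise, and this half-tree contains both $T_{u,e}$ and $B(u,i)$. Put $f_n=g_0g_1\cdots g_n$. All the $f_n$ with $n\geq i$ induce the same permutation of $B(u,i)$, so $f_n$ converges to an automorphism $f$. As $G$ is closed, $f\in G_{(T_{u,e})}\leq G^*$. From $f_{n+1}=ghf_nh^{-1}$ we get $f=ghfh^{-1}$, and so $g=(fhf^{-1})h^{-1}\in N$.
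\eop

{\em Remark.} This is the proof of \cite[Theorem~6]{MV} with a limit of commutators replaced by a single commutator, in the manner of \cite[Lemme~4.3]{Tits}. For locally compact $G$ the simplicity of $G^*$ can also be derived from \cite{CRW1}, where it is shown that the subgroup generated by the closures of the contraction groups in a topologically simple totally disconnected locally compact group is simple or trivial. Neither argument says whether $G^*$ is closed.

\section{Groups acting on locally finite trees}

\subsection{Two lemmas on products}

The first lemma is the key to the positive results. It says that an expression as a product of commutators modulo a larger normal subgroup can be corrected to one modulo a smaller normal subgroup, without increasing the number of factors. Successive approximation of this kind is familiar from the study of commutators in profinite groups, see \cite{NS}.

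\begin{lemm}\label{LComm}
Let $W$ be a subgroup of a group $G$. For $1\leq i\leq n$ let $s_i\in G$ and $U_i\leq W$ be such that $s_iU_is_i^{-1}\leq W$, and set
$$C=\{(u_1^{-1}s_1u_1s_1^{-1})\cdots(u_n^{-1}s_nu_ns_n^{-1})\mid u_i\in U_i\}.$$
Suppose that $A$ is a normal subgroup of $W$ and that $D_i\leq A\cap U_i$ are subgroups such that each $D_i'=s_iD_is_i^{-1}$ is normal in $W$. Then $CA'=CA$, where $A'=D_1'\cdots D_n'A$.
\end{lemm}

{\em Proof.} Take an element $a_1\cdots a_n$ of $C$, where $a_i=u_i^{-1}s_iu_is_i^{-1}\in W$. Replacing $u_i$ by $u_id_i$ with $d_i\in D_i$ replaces $a_i$ by $d_i^{-1}a_i(s_id_is_i^{-1})$, which is congruent to $a_i(s_id_is_i^{-1})$ modulo $A$. Hence $CA$ contains $a_1D_1'\cdots a_nD_n'A$. Since the $D_i'$ are normal in $W$, this set is $a_1\cdots a_nA'$. So $CA'\subseteq CA$, and the other inclusion is clear.
\eop

The second lemma is the classical argument of Dietzmann.

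\begin{lemm}\label{LDietz}
Let $S$ be a union of $n$ subgroups of a group and suppose that $S$ is invariant under conjugation by its own elements. Then every element of $\langle S\rangle$ is a product of $n$ elements of $S$.
\end{lemm}

{\em Proof.} In a product of more than $n$ elements of $S$, two factors $h$ and $h'$ lie in the same subgroup. The identity $hwh'=(hh')(h'^{-1}wh')$ then shortens the product.
\eop

\subsection{Systems of subgroups}

Let $G$ be a closed group of automorphisms of a connected locally finite graph. A {\em system} is a family $N=(N_x)$ of subgroups $N_x\leq G_x$, one for each vertex, such that $gN_xg^{-1}=N_{g(x)}$ for all $g\in G$. In particular $N_x$ is normal in $G_x$. Systems are ordered by inclusion at every vertex, and $N$ is {\em open} if every $N_x$ is open. Define a system $\partial N\geq N$ by
$$(\partial N)_x=\langle\, N_y\cap G_x\mid y\in B(x,1)\,\rangle .$$
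The operation $\partial$ preserves the order. If $G$ has finitely many orbits on vertices and $N$ is open, then the sequence $N\leq\partial N\leq\partial^2N\leq\cdots$ is eventually constant, because $N_x$ has finite index in $G_x$. Its final value is denoted by $\partial^\infty N$. We set
$$K^k=(G_x^{[k]})\qquad\mbox{and}\qquad L^k=\partial^\infty K^k .$$

\begin{lemm}\label{LResidual}
Let $T$ be a locally finite tree and $G$ a closed subgroup of $\aut T$ that acts without inversion and has finitely many orbits on $VT$. Put $R=G^{(\infty)}$. Then $R_x=\bigcap_k L^k_x$ for every vertex $x$, and $R$ is generated by the groups $R_x$.
\end{lemm}

{\em Proof.} Let $O$ be an open normal subgroup of $G$. As there are finitely many orbits, there is a $k$ such that $O$ contains $G_x^{[k]}$ for all $x$, and then $O$ contains $L^k_x$. Every open subgroup of finite index contains such an $O$, so $\bigcap_kL^k_x\leq R_x$.

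Now fix $k$. Since $\partial L^k=L^k$, for each edge $e=\{x,y\}$ the groups $L^k_x\cap G_e$ and $L^k_y\cap G_e$ are equal; call this group $L^k_e$. In the quotient graph of groups of the action of $G$, replace each $G_x$ by $G_x/L^k_x$ and each $G_e$ by $G_e/L^k_e$. The edge maps remain injective, and we get a finite graph of finite groups. Its fundamental group is $G/O_k$, where $O_k$ is the open normal subgroup generated by all the $L^k_x$. Hence $O_k\cap G_x=L^k_x$, and $G/O_k$ is residually finite, so that $R\leq O_k$. Thus $R_x\leq L^k_x$, and the first statement follows.

Let $R'$ be the normal subgroup of $G$ generated by all the $R_x$. The compact groups $L^k_x$ decrease to $R_x$, so we can choose $k$ with $L^k_x\leq R_xG_x^{[1]}$ for all $x$. If $x$ and $y$ are adjacent then $L^k_x=R_x(L^k_x\cap G_y)\leq R'L^k_y$. The group $R'L^k_x$ is therefore independent of $x$, and so it contains $O_k$ and hence $R$. It follows that $R=R'(R\cap L^k_x)=R'$.
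\eop

\subsection{Normal subgroups with finitely many orbits}

\begin{theo}\label{TMain}
Let $T$ be a locally finite tree and $G$ a closed subgroup of $\aut T$.

(i) Every normal subgroup of $G$, closed or not, that has finitely many orbits on the vertices of $T$ contains $G^{(\infty)}$.

(ii) If $G$ is compactly generated and topologically simple then $G$ is simple.
\end{theo}

{\em Proof.} (i) Let $M$ be such a normal subgroup. By subdividing every edge we may assume that $G$ acts without inversion. In view of Lemma~\ref{LResidual} we have to show that $\bigcap_kL^k_x\leq M$ for every vertex $x$. The difficulty is that the number of applications of $\partial$ needed to get from $K^k$ to $L^k$ may grow with $k$. Lemma~\ref{LComm} will absorb all but a bounded number of them.

\medskip

{\bf Step 1} is to fix a compact subset $C$ of $M$. Choose a finite set $Y\subseteq VT$ meeting every $M$-orbit, let $Y'$ be the union of the balls $B(x,1)$ with $x\in Y$, and let $r\geq 1$ be at least the diameter of $Y'$. Put $W=G_{(Y')}$, so that
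$$G_y^{[r]}\leq W\leq G_y\qquad\mbox{for all }y\in Y'.$$
For each $y\in Y'$ choose $x_y\in Y$ and $s_y\in M$ with $s_y(x_y)=y$, and put $U_y=G_{x_y}^{[r]}$. Order $Y'$ in any way and let $C$ be the set defined from these data in Lemma~\ref{LComm}. Then $C$ is compact and $1\in C\subseteq M$.

Define the {\em weight} of a system $N$ by
$$w(N)=\sum_{x\in Y}|N_xG_x^{[r]}:G_x^{[r]}| .$$
It lies between $1$ and $m=\sum_{x\in Y}|G_x:G_x^{[r]}|$. If $N\leq N'$ then $w(N)\leq w(N')$, and in the case of equality $N'_y=N_y(N'_y\cap G_y^{[r]})$ for every vertex $y$.

\medskip

{\bf Step 2} is to show that if $w(\partial^jN)=w(N)$ then, for all $x\in Y$,
\begin{equation}\label{EAbsorb}
(\partial^jN)_x\subseteq N_x\,C\,P,\qquad\mbox{where }P=\prod_{z\in Y}\big((\partial N)_z\cap W\big).
\end{equation}
Note that the right hand side does not depend on $j$. For $y\in Y'$ put $D^i_y=(\partial^iN)_y\cap G_y^{[r]}$. These groups and $P$ are normal subgroups of $W$, and so are
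$$A_i=P\prod_{x\in Y}D^i_x\qquad\mbox{and}\qquad A_i'=P\prod_{y\in Y'}D^i_y .$$
Since $s_yD^i_{x_y}s_y^{-1}=D^i_y$, Lemma~\ref{LComm} gives $CA_i'=CA_i$.

Let $i\leq j$ and $x\in Y$. For $y\in B(x,1)$ the assumption on the weights gives $(\partial^iN)_y=N_yD^i_y$, and since $D^i_y\leq G_x$ we get
$$(\partial^iN)_y\cap G_x=(N_y\cap G_x)D^i_y .$$
The product $E=\prod_{y\in B(x,1)}D^i_y$ is a subgroup of $W$ normalized by $G_x$. Therefore $(\partial^{i+1}N)_x=(\partial N)_xE$ and
$$D^{i+1}_x\leq(\partial^{i+1}N)_x\cap W=\big((\partial N)_x\cap W\big)E\leq A_i' .$$
Thus $A_{i+1}\leq A_i'$, and $CA_{i+1}\subseteq CA_i'=CA_i$. As $A_0=P$, induction gives $D^j_x\subseteq CA_j\subseteq CP$. Now (\ref{EAbsorb}) follows from $(\partial^jN)_x=N_xD^j_x$.

\medskip

{\bf Step 3} is to reach $\partial^\infty N$ in $m$ moves. For an open system $N$ the sequence $(\partial^iN)$ has finitely many distinct terms. Let $\widetilde N$ be the largest of them that has the same weight as $N$, and put $\Sigma N=\partial\widetilde N$. Either $w(\Sigma N)>w(N)$, or else $\Sigma N=\widetilde N=\partial^\infty N$. The weight cannot increase $m$ times and $\Sigma$ fixes $\partial^\infty N$, so $\Sigma^mN=\partial^\infty N$. In particular $L^k=\Sigma^mK^k$, with $m$ independent of $k$.

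\medskip

{\bf Step 4} is to let $k$ tend to infinity. Call a sequence $(S_k)$ of subsets of $G$ {\em tame} if there is a compact set $Q\subseteq M$ such that every open subset of $G$ containing $Q$ contains $S_k$ for all large $k$. Tameness is preserved by passing to subsets, by conjugating with a fixed element of $G$, and by forming termwise unions and products of two tame sequences. For products, use that if $Q_1,Q_2$ are compact and $Q_1Q_2$ lies in an open set $O$, then $O_1O_2\subseteq O$ for some open sets $O_i\supseteq Q_i$. The constant sequence $C$ is tame.

Call a sequence $(N^k)$ of open systems tame if $(N^k_x)$ is tame for every vertex $x$. It is enough to check this for $x\in Y$. Suppose $(N^k)$ is tame. The union of the groups $N^k_y\cap G_x$ with $y\in B(x,1)$ is invariant under conjugation by $G_x$, so Lemma~\ref{LDietz}, with $n=|B(x,1)|$, shows that $(\partial N^k)$ is tame. By (\ref{EAbsorb}) the sequence $(\widetilde{N^k})$ is then tame, and applying $\partial$ once more we see that $(\Sigma N^k)$ is tame.

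The sequence $(K^k)$ is tame, with $Q=\{1\}$. By Step 3 so is $(L^k)$. Hence for each $x$ there is a compact set $Q\subseteq M$ such that $\bigcap_kL^k_x$ lies in every open set containing $Q$, and therefore in $Q$. This proves (i).

\medskip

(ii) If $G$ is finite there is nothing to prove. Otherwise $G$ has no proper open normal subgroup of finite index, so $G^{(\infty)}=G$. Let $Q$ be a compact generating set, $x$ a vertex not fixed by $G$, and $S$ the subtree spanned by the finite set $\{x\}\cup Qx$. The union $T'$ of the $G$-translates of $S$ is a subtree on which $G$ has finitely many orbits. The action on $T'$ is faithful by topological simplicity, and it has compact open stabilizers, so we may regard $G$ as a closed subgroup of $\aut T'$. A non-trivial normal subgroup of $G$ is dense, so it has the same orbits on $T'$ as $G$. By (i) it is equal to $G$.
\eop

\begin{coro}\label{CMV}
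Let $T$ be a locally finite tree and let $G\leq\aut T$ be closed and geometrically dense, with property H. Suppose that $G^{++}$ is compactly generated, as is the case when it has finitely many orbits on $VT$. Then $G^*=G^{++}$, every non-trivial subgroup of $G$ normalized by $G^{++}$ contains $G^{++}$, and $G^{++}$ is simple.
\end{coro}

{\em Proof.} By Theorem~\ref{TStar} the group $G^{++}$ is topologically simple. By Theorem~\ref{TMain}(ii) it is simple, so it equals its normal subgroup $G^*$. Now apply Theorem~\ref{TStar} again.
\eop

\begin{coro}\label{CBM}
Let $T$ be a locally finite tree with all degrees at least $3$ and let $G$ be a closed subgroup of $\aut T$ that is doubly transitive on the ends of $T$. Then $G^{(\infty)}$ is simple.
\end{coro}

{\em Proof.} By \cite[Lemma~3.1.1 and Proposition~3.1.2]{BM} the closed subgroup $G^{(\infty)}$ is topologically simple and edge transitive. It is therefore compactly generated, and Theorem~\ref{TMain}(ii) applies.
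\eop

\section{Topologically simple groups with dense normal subgroups}

\subsection{A compactly generated group}

The group in the next theorem is defined by prescribing local actions, as in the universal groups of Burger and Mozes \cite{BM} and the box product of Smith \cite{Smith}. Affine groups over $\Q_p$ have been used to build local actions in \cite{CFG}, for another purpose. Those constructions give groups with Tits' independence property. Here the local actions at neighbouring vertices are instead tied together by a $p$-adic integer, which changes only by ordinary integers as one moves through the tree.

\begin{theo}\label{TCounter}
Let $p$ be an odd prime and $T$ the regular tree of countably infinite degree. There is a closed, geometrically dense, edge transitive subgroup $G$ of $\aut T$ with property H and compact edge stabilizers, such that $G$ is compactly generated, $G=G^{++}$ and $G/G^*\cong \Z_p/\Z$. In particular $G$ belongs to $\mathcal S$ and is not simple, nor even perfect.
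\end{theo}

{\em Proof.} {\bf Step 1} is to find, for $i=1,2$, a countably infinite discrete set $\Omega_i$ and a compactly generated metrizable locally compact group $F_i$ with the following properties.

\medskip

{\bf (a)} $F_i$ acts continuously, faithfully and transitively on $\Omega_i\times\Z_p$ by maps of the form $f(\omega,k)=(f(\omega),\,k+\beta(f,\omega))$. The stabilizers of the points of $\Omega_i$ are compact and open.

{\bf (b)} For each $f\in F_i$ the class of $\beta(f,\omega)$ in $\Z_p/\Z$ does not depend on $\omega$.

{\bf (c)} The normal subgroup $F_i^0$ generated by the stabilizers of the points of $\Omega_i\times\Z_p$ is transitive on $\Omega_i$.

{\bf (d)} $F_1^0$ contains the map $(\omega,k)\mapsto(\omega,k+2)$.

{\bf (e)} $F_2$ acts faithfully on $\Omega_2$.

\medskip

Let $\Omega_1=\Z^2$ and $J=\left(\begin{smallmatrix}1&-1\\1&0\end{smallmatrix}\right)$. This matrix has order $6$, and $\det J=\det(I-J)=1$. For $t\in\Z_p$ and $a\in\Z^2$ define
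\begin{gather*}
z_t(\omega,k)=(\omega,k+t),\qquad \rho(\omega,k)=(J\omega,k),\\
\tau_a(\omega,k)=(\omega+a,\,k+\det(a,\omega)).
\end{gather*}
The maps $z_t$ commute with all of these, and
$$\tau_a\tau_b=z_{\det(a,b)}\tau_{a+b},\qquad \rho\tau_a\rho^{-1}=\tau_{Ja}.$$
So the products $z_t\tau_a\rho^j$ form a group $F_1$. We topologize it by declaring the central subgroup $\{z_t\}\cong\Z_p$ to be open. Compact generation, (a) and (b) are immediate. Since $\rho$ fixes $(0,0)$, the group $F_1^0$ contains $\tau_a\rho\tau_a^{-1}\rho^{-1}$, which is of the form $z_t\tau_{(I-J)a}$. Hence for every $b\in\Z^2$ it contains some $z_t\tau_b$, giving (c). It then contains the commutators $\tau_a\tau_b\tau_a^{-1}\tau_b^{-1}=z_{2\det(a,b)}$, giving (d).

Let $F_2$ be the group of affine maps $f\colon\xi\mapsto A\xi+b$ of $\Q_p^2$ with $\det A\in 1+p\Z_p$. The equation $\det A=(1+p)^{\phi(f)}$ defines a continuous homomorphism $\phi\colon F_2\to\Z_p$. The setwise stabilizer $U$ of $\Z_p^2$ is a compact open subgroup with $\phi(U)=\Z_p$, so $F_2=(\ker\phi)U$. Let $\Omega_2$ be the set of images of $\Z_p^2$ under $F_2$, and put $f(\omega,k)=(f(\omega),k+\phi(f))$. For $\xi\in\Q_p^2$ the sets $\xi+(p^n\Z_p\times p^{-n}\Z_p)$, $n\in\Z$, belong to $\Omega_2$ and have intersection $\{\xi\}$. This gives (e), and (a) and (b) follow. The group $\ker\phi=\Q_p^2\rtimes{\rm SL}_2(\Q_p)$ is generated by the translations along the coordinate axes and the unipotent triangular matrices. Each of these is conjugated into $U\cap\ker\phi$, the stabilizer of the point $(\Z_p^2,0)$, by a power of $\diag(p,p^{-1})$. So $F_2^0=\ker\phi$, giving (c), and $F_2$ is generated by $U$ and $\diag(p,p^{-1})$.

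\medskip

{\bf Step 2} is to define $G$. Let $V_1$ and $V_2$ be the two parts of the bipartition of $T$, and let $E(v)$ be the set of edges at a vertex $v$. For each $v\in V_i$ fix a bijection $\lambda_v\colon E(v)\to\Omega_i$. Let $G$ be the set of automorphisms $g$ of $T$ that preserve $V_1$ and $V_2$ and admit a function $c_g\colon ET\to\Z_p$ such that, for $i=1,2$ and every $v\in V_i$, the permutation
$$\sigma(g,v)\colon\ (\lambda_v(e),k)\longmapsto\big(\lambda_{g(v)}(g(e)),\ k+c_g(e)\big)\qquad(e\in E(v),\ k\in\Z_p)$$
belongs to $F_i$. Every edge has an end-vertex in $V_2$, so by (e) the function $c_g$ is determined by $g$. The set $G$ is a group, with
\begin{equation}\label{ECocycle}
c_{gh}(e)=c_g(h(e))+c_h(e),\qquad \sigma(gh,v)=\sigma(g,h(v))\,\sigma(h,v).
\end{equation}
In particular we have homomorphisms
$$\sigma_v\colon G_v\to F_i,\ \ g\mapsto\sigma(g,v),\qquad\mbox{and}\qquad\chi_e\colon G_e\to\Z_p,\ \ g\mapsto c_g(e).$$

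The map $\sigma_v$ is surjective. Indeed, given $f\in F_i$, we construct $g$ and $c_g$ outwards from $v$. The equation $\sigma(g,v)=f$ prescribes them on $E(v)$. When a new vertex $w\in V_j$ is reached along an edge $e$, the values $g(w)$, $g(e)$ and $c_g(e)$ are known and nothing is yet prescribed on the other edges at $w$. By (a) some element of $F_j$ maps $(\lambda_w(e),0)$ to $(\lambda_{g(w)}(g(e)),c_g(e))$, and we take it as $\sigma(g,w)$.

So $G_v$ is transitive on $E(v)$ for every $v$. It follows that $G$ is edge transitive and geometrically dense, and that $G=\langle G_u,G_v\rangle$ for every edge $\{u,v\}$.

\medskip

{\bf Step 3} is to show that $G_e$ is compact and $\chi_e$ is continuous. Suppose that some edge $e'$ at a vertex $v\in V_i$ has a finite $G_e$-orbit. Then the elements $\sigma(g,v)$ with $g\in G_e$ map $\lambda_v(e')$ into a finite subset of $\Omega_i$. By (a) they lie in a compact subset of $F_i$, and so every edge at $v$ has a finite $G_e$-orbit. By induction on the distance from $e$, these conclusions hold at every vertex.

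A diagonal argument now shows that every sequence in $G_e$ has a subsequence $(g_n)$ such that, for every vertex $v$, the sequences $g_n(v)$ and $g_n^{-1}(v)$ are eventually constant and $\sigma(g_n,v)$ converges. Then $g_n$ converges to an automorphism $g$, the functions $c_{g_n}$ converge pointwise, and $g\in G_e$ with $c_g=\lim c_{g_n}$. As $\aut T$ is metrizable, this proves both claims.

Hence $G$ is locally compact, and therefore closed in $\aut T$. If $v$ is an end-vertex of $e$ then $G_e$ is the preimage under $\sigma_v$ of an open subgroup of the compactly generated group $F_i$. So $G_v$ is generated by $G_e$ and finitely many other elements, and $G$ is compactly generated.

\medskip

{\bf Step 4} is to show that $G$ has property H and that $G=G^{++}$. Let $e=\{u,v\}$ and $g\in\ker\chi_e$. The automorphism $g'$ that agrees with $g$ on $T_{v,e}$ and is trivial on $T_{u,e}$ belongs to $G$: let $c_{g'}$ equal $c_g$ on the edges of $T_{v,e}$ and $0$ on all other edges. Since $g'^{-1}g$ is trivial on $T_{v,e}$, we get
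$$\ker\chi_e\leq G^* .$$
If $v\in V_i$ then $\sigma_v(\ker\chi_e)$ is the stabilizer of $(\lambda_v(e),0)$ in $F_i$. By (a) and (c) this stabilizer acts non-trivially on $\Omega_i$. So $g$ can be chosen with $g'\neq 1$, and $G$ has property H.

We also see that the normal subgroup $\sigma_v(G^*\cap G_v)$ of $F_i$ contains $F_i^0$. By (c) the group $G^*$ is edge transitive, and thus $G=G^*G_e$. By (d), applied at the end-vertex of $e$ in $V_1$, there is $g\in G^*\cap G_e$ with $\chi_e(g)=2$. Since $p$ is odd, $2\Z$ is dense in $\Z_p$. The compact group $G^{++}\cap G_e$ is therefore mapped onto $\Z_p$ by $\chi_e$. It contains $\ker\chi_e$, so it is all of $G_e$. Hence $G^{++}=G$, and $G$ is topologically simple by Theorem~\ref{TStar}. It is not discrete because the compact group $G_e$ is infinite.

\medskip

{\bf Step 5} is to identify $G/G^*$. By (b) and the connectedness of $T$, the class
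$$\Phi(g)=c_g(e)+\Z\in\Z_p/\Z$$
does not depend on $e$, and by (\ref{ECocycle}) the map $\Phi$ is a homomorphism on $G$. If $g$ fixes a half-tree pointwise then it fixes every edge at some $w\in V_2$, and by (e) the function $c_g$ vanishes on $E(w)$. Thus $G^*\leq\ker\Phi$. So the group $\Lambda=\chi_e(G^*\cap G_e)$ satisfies $2\Z\leq\Lambda\leq\Z$. By Step 4,
$$G/G^*\cong G_e/(G^*\cap G_e)\cong\Z_p/\Lambda ,$$
and this is isomorphic to $\Z_p/\Z$ because multiplication by $2$ is an automorphism of $\Z_p$.
\eop

\subsection{A group acting on a locally finite tree}

In Corollary~\ref{CMV} it is not enough that $G$, rather than $G^{++}$, is compactly generated. The example is defined by conditions on the parities of the local actions, a device used by Radu \cite{Radu}.

\begin{theo}\label{TFive}
Let $T$ be the regular tree of degree $5$. There is a closed, geometrically dense, vertex transitive subgroup $G$ of $\aut T$ with property H such that $G^{++}/G^*$ maps onto $\prod_{n\geq 1}(\Z/2\Z)\big/\bigoplus_{n\geq 1}(\Z/2\Z)$. In particular $G^{++}$ is not simple.
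\end{theo}

{\em Proof.} Give each vertex an integer {\em height}, so that a vertex of height $n$ has two upper neighbours of height $n+1$ and three lower neighbours of height $n-1$. Number the lower neighbours of every vertex with $1,2,3$. Write $v\approx w$ if $v$ and $w$ have the same height and no vertex on the path between them is higher. This is an equivalence relation, preserved by every automorphism $g$ that changes heights by a constant. For such $g$ let $\varepsilon(g,v)\in\Z/2\Z$ be the parity of the permutation of $\{1,2,3\}$ by which $g$ maps the lower neighbours of $v$ to those of $g(v)$. Then
$$\varepsilon(gh,v)=\varepsilon(g,h(v))+\varepsilon(h,v).$$
So those $g$ for which $\varepsilon(g,\cdot)$ is constant on each $\approx$-class form a closed subgroup $G$ of $\aut T$.

When such an automorphism is built outwards from a subtree, the image of only one neighbour is prescribed at each new vertex, and both parities are available there. Choosing parity $0$ everywhere, we see that $G$ is vertex transitive and that $G_v$ is transitive both on the upper and on the lower neighbours of $v$. Hence $G$ is geometrically dense and edge transitive.

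Fix a ray $v_0,v_1,\ldots$ in which $v_n$ has height $n$, and put $e_n=\{v_n,v_{n+1}\}$. The $\approx$-class of $v_n$ lies in $T_{v_n,e_n}$. For $n\geq 1$ we can therefore build $g_n\in G$ that fixes the ray and $T_{v_{n+1},e_n}$ pointwise, with $\varepsilon(g_n,\cdot)$ the characteristic function of this class. To do so, transpose the two lower neighbours of $v_n$ other than $v_{n-1}$, fix all other neighbours of $v_0,\ldots,v_n$, and continue outwards. Every half-tree contains a $G$-translate of $T_{v_1,e_1}$, so the conjugates of $g_1$ show that $G$ has property H.

The height preserving elements of $G$ form a closed subgroup $G_0$, which contains $G^{++}$. For $g\in G_0$ let $\Phi(g)$ be the class of the sequence $(\varepsilon(g,v_n))_{n\geq 1}$ modulo the finitely supported sequences. If $(w_n)_{n\geq n_0}$ is any ray in which $w_n$ has height $n$, then $v_n\approx w_n$ for all large $n$. So $\Phi$ can be computed on any such ray, and it follows that $\Phi$ is a homomorphism. Every half-tree contains such a ray, because each vertex has two upper neighbours. Hence $G^*\leq\ker\Phi$.

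On the compact subgroup of $G^{++}$ fixing all the $v_n$, the map $g\mapsto(\varepsilon(g,v_n))_{n\geq 1}$ is a continuous homomorphism to $\prod_{n\geq 1}(\Z/2\Z)$. It takes $g_n$ to the $n$-th unit vector, so its image is dense as well as closed. Therefore $\Phi$ is surjective on $G^{++}$.
\eop

\section*{Appendix A: Compactly generated topologically simple groups}

Lemma~\ref{LComm} gives information even when there is no tree. A subgroup is {\em locally normal} if its normalizer is open, and {\em commensurated} if it meets each of its conjugates in a subgroup of finite index in both. The existence and simplicity of $M$ in the next theorem are proved in \cite{CRW1} for groups with a non-trivial contraction group. The statement about compact subgroups is property (S1) of \cite{CRW2}, which is proved there for groups that are weakly decomposable or have a topologically finitely generated compact open subgroup.

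\begin{theo}\label{TS}
Every group $G\in\mathcal S$ has a smallest non-trivial normal subgroup $M$. The group $M$ is simple, and it contains an infinite compact subgroup that is locally normal and commensurated in $G$. In particular, if every such compact subgroup of $G$ is open then $G$ is simple.
\end{theo}

{\em Proof.} The group $G$ acts vertex transitively, with compact open stabilizers, on a connected locally finite graph $X$ (a Cayley--Abels graph, see \cite[Section~4.1]{CRW2}). An infinite profinite group is not topologically simple, so $G$ is not compact and the action is faithful. Fix a vertex $o$.

Call a system $N$ {\em saturated} if all the $N_x$ are closed and $N_y\cap G_y^{[2]}\leq N_x$ whenever $x$ and $y$ are adjacent. The system $(G_x)$ is saturated, and so is every intersection of saturated systems. Let $N$ be saturated and non-trivial. Then $N_o$ is compact and locally normal, and it is commensurated because $X$ is connected. It is infinite, since otherwise its elements would have open centralizers, and in a group in $\mathcal S$ only the identity has an open centralizer \cite[Theorem~4.8]{BaErWe}. Also $N_o\not\leq G_o^{[2]}$, since otherwise all the groups $N_x$ would be equal and would fix every vertex.

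For a non-trivial saturated system $P$, let $P^\flat$ be the intersection of all saturated systems $N\leq P$ with $N_o$ open in $P_o$. These systems are non-trivial, they are closed under finite intersections, and each $N_o$ meets the compact set $G_o\setminus G_o^{[2]}$. So $P^\flat$ is again non-trivial and saturated.

We claim that {\em every vertex transitive subgroup $H\leq G$ normalized by $P_o$ contains all the groups $P^\flat_x$.} For $y\in B(o,1)$ choose $s_y\in H$ with $s_y(o)=y$. Form the set $C$ of Lemma~\ref{LComm} with $W=G_o^{[1]}$ and $U_y=P_o\cap G_o^{[2]}$. It is a compact subset of $H$ containing $1$. Given $k\geq 2$, define systems $N^i$ by
$$N^0_x=P_x\cap G_x^{[k]},\qquad N^{i+1}_x=N^i_x\prod_{y\in B(x,1)}\big(N^i_y\cap G_y^{[2]}\big).$$
All the factors are normal subgroups of $G_x^{[1]}$. These systems increase, they lie below $P$, and $N^0_o$ is open in $P_o$. So they become constant at a saturated system that contains $P^\flat$. Lemma~\ref{LComm} gives $CN^{i+1}_o=CN^i_o$ for all $i$, and hence $P^\flat_o\subseteq CN_o^0\subseteq CG_o^{[k]}$. As $k$ is arbitrary and $C$ is closed, $P^\flat_o\subseteq C\subseteq H$. The claim follows on conjugating by elements of $H$.

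Now let $P=(G_x)^\flat$ and let $M$ be the non-trivial normal subgroup generated by all the $P_x$. Every non-trivial normal subgroup of $G$ is dense and hence vertex transitive, so by the claim for the system $(G_x)$ it contains $M$. Let $H$ be a non-trivial normal subgroup of $M$. The normalizer of $\overline H$ is closed and contains the dense subgroup $M$, so $\overline H=G$ and $H$ is vertex transitive. By the claim for $P$, the group $H$ contains the subgroup generated by all the $P^\flat_x$. That is a non-trivial normal subgroup of $G$, so $H=M$, and $M$ is simple. Finally, $P_o$ is the required compact subgroup. If it is open then $M$ is open, hence closed, and so $M=G$.
\eop

\begin{thebibliography}{99}

\bibitem{BEW} C. Banks, M. Elder and G. A. Willis, Simple groups of automorphisms of trees determined by their actions on finite subtrees, {\em J. Group Theory} {\bf 18} (2015), 235--261.

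\bibitem{BaErWe} Y. Barnea, M. Ershov and T. Weigel, Abstract commensurators of profinite groups, {\em Trans. Amer. Math. Soc.} {\bf 363} (2011), 5381--5417.

\bibitem{BM} M. Burger and S. Mozes, Groups acting on trees: from local to global structure, {\em Publ. Math. IH\'ES} {\bf 92} (2000), 113--150.

\bibitem{CRW1} P.-E. Caprace, C. D. Reid and G. A. Willis, Limits of contraction groups and the Tits core, {\em J. Lie Theory} {\bf 24} (2014), 957--967.

\bibitem{CRW2} P.-E. Caprace, C. D. Reid and G. A. Willis, Locally normal subgroups of totally disconnected groups. Part II: Compactly generated simple groups, {\em Forum Math. Sigma} {\bf 5} (2017), e12.

\bibitem{CFG} I. Castellano, J. Fari\~na-Asategui, M. E. Garciarena, B. Marchionna, M. Quick, C. D. Reid, S. M. Smith, S. Tornier, M. Vannacci and J. S. Wilson, Uncountably many local isomorphism types of compactly generated simple groups, arXiv:2609.17410.

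\bibitem{Marquis} T. Marquis, Abstract simplicity of locally compact Kac--Moody groups, {\em Compos. Math.} {\bf 150} (2014), 713--728.

\bibitem{MV} R. G. M\"oller and J. Vonk, Normal subgroups of groups acting on trees and automorphism groups of graphs, {\em J. Group Theory} {\bf 15} (2012), 831--850. Results are numbered as in arXiv:1209.3625.

\bibitem{NS} N. Nikolov and D. Segal, Generators and commutators in finite groups; abstract quotients of compact groups, {\em Invent. Math.} {\bf 190} (2012), 513--602.

\bibitem{Radu} N. Radu, A classification theorem for boundary 2-transitive automorphism groups of trees, {\em Invent. Math.} {\bf 209} (2017), 1--60.

\bibitem{Serre} J.-P. Serre, {\em Trees}, Springer, Berlin, 1980.

\bibitem{Smith} S. M. Smith, A product for permutation groups and topological groups, {\em Duke Math. J.} {\bf 166} (2017), 2965--2999.

\bibitem{Tits} J. Tits, Sur le groupe des automorphismes d'un arbre, in {\em Essays on topology and related topics (M\'emoires d\'edi\'es \`a Georges de Rham)}, Springer, New York, 1970, 188--211.

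\bibitem{Willis} G. A. Willis, Compact open subgroups in simple totally disconnected groups, {\em J. Algebra} {\bf 312} (2007), 405--417.

\end{thebibliography}

\end{document}
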